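\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{ques*}{Question}
\theoremstyle{definition}
\newtheorem{Remark}[thm]{Remark}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}

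\title[Central zeros of Rankin--Selberg twists]{Central zeros of Rankin--Selberg twists determine cuspidal representations of $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zarhin asked whether an abelian variety is determined up to isogeny by its ranks over all finite extensions. We answer the automorphic analogue of this question for $\GL_n$ over any number field. Given finitely many distinct unitary cuspidal representations, we find a unitary cuspidal twist for which a chosen one of their $L$-functions has a simple central zero and the others do not vanish. More generally, their zeros near the central point can be made simple, placed on the critical line, and arranged in any prescribed order. The results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

Faltings' isogeny theorem shows that an abelian variety over a number field is determined up to isogeny by its local $L$-factors. Zarhin (see \cite{PZ}) asked whether it is also determined by its Mordell--Weil ranks over all finite extensions, and Mazur and Rubin (\cite{MR}) studied a similar question for Selmer groups. Under the Birch and Swinnerton-Dyer conjecture, Zarhin's question concerns the central orders of vanishing of the twists of an $L$-function.

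On the automorphic side, Luo and Ramakrishnan (\cite{LR}) proved that a holomorphic newform is determined by the central \emph{values} of its quadratic twists. Orders of vanishing are harder to use, since one has to produce a zero of one $L$-function at a point where another does not vanish. The usual source of central zeros is a root number $-1$, and it is insufficient here. For example, two eigenforms of level one and the same weight have the same root number against every orthogonal twist.

The zeros of two different $L$-functions have been compared by Murty--Murty (\cite{MM}), Bombieri--Perelli (\cite{BP}), Booker (\cite{Bo}) and Raghunathan (\cite{Ra}), among others. These works find points where the multiplicities differ, but do not place them on the critical line. Zeros on the critical line are known in low degree. For recent results, see Alp\"oge--Furman (\cite{AF}) for the zeta function, and Conrey--Kwan--Lin--Turnage-Butterbaugh (\cite{CKLT}) for Dirichlet twists in degrees two and three.

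In this paper we allow twists by cusp forms of higher rank, and show that central vanishing then determines a cuspidal representation of any degree.

\subsection{Determination problem}
Let $F$ be a number field with adele ring $\bA$. Let $\cA_n$ be the set of unitary cuspidal automorphic representations of $\GL_n(\bA)$. Central characters are not normalized, so $\cA_n$ is stable under twisting by $|\det|^{\ii t}$ for $t\in\bR$. For $\pi\in\cA_n$ and $\sigma\in\cA_N$ with $N>n$, the finite part $L(s,\pi\times\sigma)$ of the Rankin--Selberg $L$-function is entire. Put
\[
r(\pi,\sigma)=\ord_{s=1/2}L(s,\pi\times\sigma).
\]
The automorphic form of Zarhin's question is then as follows.

\begin{ques*}
Is $\pi$ determined by the function $\sigma\mapsto r(\pi,\sigma)$? Is it determined already by the set of $\sigma$ for which $L(\frac12,\pi\times\sigma)=0$?
\end{ques*}

\subsection{Main result}
Both answers are affirmative. Fix pairwise non-isomorphic representations $\pi_a\in\cA_{n_a}$ for $1\le a\le r$. Fix also a finite set $S$ of places which contains the archimedean places, at least one finite place, and all places where $F$ or some $\pi_a$ is ramified.

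\begin{thmA}\label{T:main}
\leavevmode
\begin{itemize}
\item[(1)] For every $N$ that is large in terms of $n_1,\ldots,n_r$, there are infinitely many $\sigma\in\cA_N$ such that
\[
r(\pi_1,\sigma)=1\quad\text{and}\quad r(\pi_2,\sigma)=\cdots=r(\pi_r,\sigma)=0.
\]
\item[(2)] Let $a_1,\ldots,a_d$ be any sequence in $\{1,\ldots,r\}$. There are $N_0$ and $R_0>0$, depending only on this sequence and on $n_1,\ldots,n_r$, with the following property. Fix $N\ge N_0$. For every prime $\fq$ of sufficiently large norm $q$, there is $\sigma\in\cA_N$, whose conductor away from $S$ is $\fq$, such that
\[
\prod_{a=1}^r L(s,\pi_a\times\sigma)
\]
has exactly $d$ zeros, counted with multiplicity, in the disc $|s-\frac12|<R_0/\log q$. These zeros are $\frac12+\ii t_j$ with $t_1<\cdots<t_d$ real, and the $j$-th one belongs to $L(s,\pi_{a_j}\times\sigma)$.
\end{itemize}
\end{thmA}

No self-duality, algebraicity or Ramanujan hypothesis is imposed. Applying (1) with each $\pi_a$ in the first position gives the following.

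\begin{cor}\label{C:main}
Let $\Pi$ and $\Pi'$ be isobaric sums of unitary cuspidal representations, and let $N$ be large in terms of their degrees.
\begin{itemize}
\item[(1)] If $L(\frac12,\Pi\times\sigma)=0$ implies $L(\frac12,\Pi'\times\sigma)=0$ for all $\sigma\in\cA_N$, then every cuspidal summand of $\Pi$ occurs in $\Pi'$. In particular, $\Pi\simeq\Pi'$ when both are cuspidal.
\item[(2)] If $r(\Pi,\sigma)\le r(\Pi',\sigma)$ for all $\sigma\in\cA_N$, then $\Pi$ is an isobaric summand of $\Pi'$.
\end{itemize}
\end{cor}

\begin{Remark}
By Faltings' theorem, it follows that automorphic abelian varieties over $F$ with the same analytic ranks against all unitary cuspidal twists are isogenous. However, the twists we construct are spherical at infinity, and there is no reason for them to be algebraic. Theorem \ref{T:main} therefore does not settle Zarhin's original question on Mordell--Weil ranks, nor its variant with only quadratic twists.
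\end{Remark}

\subsection{Ingredients of the proof}
There are three ingredients:
\begin{itemize}
\item the Plancherel formula and Rankin--Selberg unfolding, applied to cuspidal Poincar\'e series of level $\fq$ on $\GL_N$;
\item a decay estimate for pseudo-Eisenstein series, which makes the off-diagonal terms negligible;
\item a weight, built from derivatives of the $L$-functions, under which each $L$-function is close to a prescribed polynomial times a nowhere vanishing factor.
\end{itemize}

The first two give a mean value formula (Proposition \ref{P:mean}). The use of Parseval's identity for second moments follows Venkatesh (\cite{Ve}), Blomer (\cite{Bl}) and Jana (\cite{Ja}); see also \cite{DJN}. Jana proposed replacing the fixed cusp form in this method by an Eisenstein series in order to reach higher moments. We use wave packets of Eisenstein series, which need no regularization. The disappearance of off-diagonal terms at large level is familiar from relative trace formulas (see \cite{Ya}). The resulting formula has the shape predicted by random matrix theory (\cite{KS}, \cite{CFKRS}), and Schur polynomials play the same role in it as in \cite{BG}. We prove only its leading term, and only in the range that we need.

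The third ingredient (Lemma \ref{L:weight}) turns mean values into exact information about zeros. It is in the spirit of Hall's use of moments to study zeros (\cite{Ha}) and of Soundararajan's resonance method (\cite{So}). The weight controls the $L$-functions on whole circles in the complex plane, so that the argument principle applies.

\subsection{An outline of this paper}
In \S\ref{S:kir}, we construct families of induced vectors with a prescribed Kirillov function.

In \S\ref{S:family}, we define the family of twists and prove an orthogonality criterion, Proposition \ref{P:orth}.

In \S\ref{S:dir}, we verify this criterion for a class of long Dirichlet polynomials. The main step is Proposition \ref{P:tight}.

In \S\ref{S:mean}, we pass from Dirichlet polynomials to $L$-functions and obtain Proposition \ref{P:mean}.

In \S\ref{S:proof}, we construct the weight and prove Theorem \ref{T:main}.

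\subsection{Notation and conventions}
For a finite place $v$, the symbols $\fo_v$, $\varpi_v$, $q_v$ have their usual meanings. Let $G=\GL_N$, with standard maximal compact subgroup $K=\prod_vK_v$. Let $U$ be the upper triangular unipotent subgroup and $\delta$ the modulus character of the Borel subgroup. The group $G$ acts on row vectors, and $P$ is the stabilizer of $e=(0,\ldots,0,1)$. For $1\le j<N$, let $V_j\subset P$ be the unipotent radical of the standard parabolic subgroup of type $(j,N-j)$. Fix a non-trivial character $\psi$ of $F\bs\bA$ unramified outside $S$, and put $\psi(u)=\psi(\sum_i u_{i,i+1})$ for $u\in U(\bA)$.

The prime $\fq\notin S$ has odd norm $q$, and $\cL=\log q$. Limits are taken as $q\to\infty$ with $N$, $S$ and the $\pi_a$ fixed. The letter $A$ denotes an arbitrarily large constant, on which implied constants may depend. The letter $B$ denotes some constant independent of $A$ and $q$. On a product of vertical lines, $dw$ means $\prod_i dw_i/2\pi\ii$. For a function $\Psi$ on $\bR^m$, put $\wh\Psi(w)=\int\Psi(\xi)e^{w\cdot\xi}d\xi$.

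We use the following standard facts about unitary cuspidal representations $\tau,\tau'$ (see \cite{Co}, and \cite{JPSS}, \cite{JS}, \cite{GS}, \cite{Sh}).
\begin{itemize}
\item The local factors $L(s,\tau_v)$ are holomorphic for $\Re s\ge\frac12$.
\item The Euler product $L^S(s,\tau\times\tilde\tau')$ converges absolutely for $\Re s>1$, and its continuation has no zero on $\Re s=1$.
\item This function is entire unless $\tau'\simeq\tau|\det|^{\ii t}$ for some $t\in\bR$, in which case its only pole is a simple one at $1+\ii t$. Away from the pole, it grows polynomially in vertical strips.
\item The completed $L$-function satisfies the usual functional equation.
\end{itemize}

\section{Kirillov functions in families}\label{S:kir}

In this section $v$ is a place of $F$, and all groups are taken over $F_v$. Let $\tau_1,\ldots,\tau_m$ be irreducible generic representations of general linear groups whose degrees add up to $N$. At archimedean places we take Casselman--Wallach representations. For $s\in\bC^m$, let $I(s)$ be the normalized induction of $\bigotimes_i\tau_i|\det|^{s_i}$ to $G$, realized on a fixed space by restriction to $K_v$. The Jacquet integral is an entire family of Whittaker functionals on $I(s)$ (\cite{CS}, \cite[\S15.4]{Wa}, \cite{Sh}). Write $W(g,f)$ for the associated Whittaker function of $f\in I(s)$.

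We call a section $s\mapsto f_s$ \emph{moderate} in the following cases. For finite $v$, it is a Laurent polynomial in the $q_v^{s_i}$. For archimedean $v$, it is entire, and each continuous seminorm of $f_s$ grows polynomially in vertical strips.

For a single representation, the next lemma is due to Gelfand--Kazhdan and to Jacquet (\cite{Jq2}). For $p$-adic families, compare \cite{CPS}. The archimedean recursion below is a variant of the one in \cite{Jq1}.

\begin{lm}\label{L:kir}
Let $\phi\in C_c^\infty(U\bs P,\psi)$. There is a moderate section $f_s$ such that $W(p,f_s)=\phi(p)$ for all $p\in P$ and all $s$. Moreover:
\begin{itemize}
\item[(1)] if $v$ is finite, every $P$-translate of $f_s$ has zero image in the $V_j$-coinvariants of $I(s)$, for $1\le j<N$;
\item[(2)] if $v$ is archimedean, the bounds on $f_s$ are uniform for $\phi$ in a bounded set.
\end{itemize}
\end{lm}

\begin{proof}
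Suppose that $v$ is finite. By \cite[\S3]{BZ}, every smooth $P$-module $\mathcal V$ contains $C_c^\infty(U\bs P,\psi)\otimes\mathcal V_{U,\psi}$ as the bottom piece of its filtration. This piece has zero $V_j$-coinvariants, and the image of $p\cdot(\phi\otimes\bar f)$ in $\mathcal V_{U,\psi}$ is $\phi(p)\bar f$. Take for $\mathcal V$ the module of all moderate sections. It contains a section $f$, supported in the open cell, whose Jacquet integral is identically $1$. Then $\phi\otimes\bar f$ has the required properties.

Suppose that $v$ is archimedean. Each $\tau_i$ is a quotient of a principal series. Its Whittaker functional pulls back to a non-zero multiple of the Jacquet integral, by uniqueness (\cite[Theorem 15.4.1]{Wa}). By induction in stages, it suffices to treat principal series $I(\chi)$, where $\chi=(\chi_1,\ldots,\chi_N)$ runs over a connected component of characters.

We construct $f_\chi(\phi)$ by induction on $N$. For $\phi$ with support in a fixed compact set, it will be linear and continuous in $\phi$, with bounds polynomial in $\chi$ on vertical strips. The case $N=1$ is trivial. Primes will denote objects attached to $\GL_{N-1}$. View $I(\chi)$ as induced from $\chi_1\otimes I(\chi')$. A Schwartz function $\Phi$ on column vectors $y\in F_v^{N-1}$, with values in $I(\chi')$, defines a vector $f\in I(\chi)$ by
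\[
f\left(\begin{pmatrix}0&1\\1_{N-1}&0\end{pmatrix}\begin{pmatrix}1_{N-1}&y\\0&1\end{pmatrix}\right)=\Phi(y)
\]
and by $f=0$ off the open cell. The representations $I(\chi')$ have moderate growth, uniformly in vertical strips up to a polynomial in $\chi'$. Hence each seminorm of $f$ is bounded by a Schwartz seminorm of $\Phi$ times a polynomial in $\chi$.

The Jacquet integral of $f$ is $\int W'(1,\Phi(y))\psi(-e'y)\,dy$. Put $\Phi^\vee(x)=\int\Phi(y)\psi(-xy)\,dy$. A change of variables gives
\[
W(\diag(a,1),f)=|\det a|^{1/2}\,W'\big(a,\Phi^\vee(e'a)\big)\qquad(a\in\GL_{N-1}).
\]
Let $\phi'(a)=|\det a|^{-1/2}\phi(\diag(a,1))$. On its support, $x=e'a$ lies in a compact subset of $F_v^{N-1}\smallsetminus\{0\}$. After a partition of unity in $x$, there is a smooth map $x\mapsto k(x)\in\GL_{N-1}$ near this set with $e'k(x)=x$. Put $\phi_x(p)=\phi'(pk(x))$ for $p\in P'$, and define
\[
\Phi^\vee(x)=k(x)^{-1}\cdot f_{\chi'}(\phi_x).
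\]
This is smooth and compactly supported in $x$, with the required bounds. For $a=pk(x)$ we obtain $W'(a,\Phi^\vee(x))=\phi_x(p)=\phi'(a)$, which completes the induction.
\end{proof}

\section{The family of twists}\label{S:family}

From now on $N>\max_a n_a$.

\subsection{Poincar\'e series}
For each finite $v\in S$, fix a unitary supercuspidal representation $\rho_v$ of $G(F_v)$. We choose them so that the product of their central characters at $-1$ is $-1$. Let $\phi_v$ be a Whittaker function of $\rho_v$ with $\phi_v(1)=1$, multiplied by the characteristic function of $\{|\det|=1\}$. For $v\mid\infty$, fix a non-zero $\phi_v\in C_c^\infty(U(F_v)\bs G(F_v)/K_v,\psi)$. Then $\phi_S=\bigotimes_{v\in S}\phi_v$ is compactly supported modulo $U$, and $\phi_S(-g)=-\phi_S(g)$.

Let $\lambda=(\lambda_v)_{v\notin S}$ run over families of partitions with at most $N$ parts, almost all zero, such that $\lambda_\fq$ has at most $N-1$ parts. Put $\|\lambda\|=\prod_v q_v^{|\lambda_v|}$ and $K_1=\{k\in K_\fq: ek\equiv e\bmod\fq\}$. Define a function $W_{\lambda_v}$ on $G(F_v)$ by
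\[
W_{\lambda_v}(u\varpi_v^{\lambda_v}k)=\psi(u)\,\delta^{1/2}(\varpi_v^{\lambda_v})\cdot
\begin{cases}1&\text{if $v\ne\fq$ and $k\in K_v$},\\ \pm1&\text{if $v=\fq$ and $k\in\pm K_1$},\end{cases}
\]
and by zero elsewhere. Let $W_\lambda=\phi_S\otimes\bigotimes_{v\notin S}W_{\lambda_v}$. These functions are even. They have disjoint supports and a common norm in $L^2(U(\bA)\bs G(\bA),\psi)$. Put $\mathsf V=2\|W_\lambda\|^2\asymp q^{-N}$.

For a sequence $c=(c_\lambda)$ which decreases rapidly in $\|\lambda\|$, put $W_c=\sum c_\lambda W_\lambda$ and
\[
\Xi_c(g)=\sum_{\gamma\in U(F)\bs P(F)}W_c(\gamma g),\qquad
\Theta_c(g)=\sum_{\gamma\in P(F)\bs G(F)}\Xi_c(\gamma g).
\]
These sums are locally finite, since $|\det g|\asymp\|\lambda\|^{-1}$ on the support of $W_\lambda$. Write $\Theta_\lambda$ for the series attached to $W_\lambda$. It has compact support on $G(F)\bs G(\bA)$. It is also cuspidal, because for finite $v\in S$ the representation generated by $\phi_v$ has no non-zero proper Jacquet module.

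\subsection{Spectral measure}
For $\sigma\in\cA_N$, let $\Theta_\lambda^\sigma\in\tilde\sigma$ be the functional $f\mapsto\int\Theta_\lambda f$ on $\sigma$. The Plancherel formula reads $\|\Theta_\lambda\|^2=\int_{\cA_N}\|\Theta_\lambda^\sigma\|^2d\sigma$, where $d\sigma$ is a multiple of Lebesgue measure on each line $\{\sigma|\det|^{\ii t}\}$. Define
\[
d\mu^0(\sigma)=\mathsf V^{-1}\|\Theta_0^\sigma\|^2\,d\sigma.
\]
The total mass of $\mu^0$ is $O(q^N)$.

Let $\alpha_v(\sigma)\in\bC^N$ be the inverse roots of $L(s,\sigma_v)$, completed by zeros. Put $s_\lambda(\sigma)=\prod_v s_{\lambda_v}(\alpha_v(\sigma))$, where $s_{\lambda_v}$ is the Schur polynomial. Then $s_\lambda(\sigma)\ll\|\lambda\|^B$ uniformly in $\sigma$. Set
\[
T_c(\sigma)=\sum_\lambda c_\lambda s_\lambda(\sigma).
\]

\begin{lm}\label{L:spec}
We have $\Theta_\lambda^\sigma=s_\lambda(\sigma)\Theta_0^\sigma$. If $\Theta_0^\sigma\neq0$, then $\sigma_\infty$ is spherical, $\sigma_v$ is an unramified twist of $\tilde\rho_v$ for finite $v\in S$, and the conductor of $\sigma$ away from $S$ is $\fq$.
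\end{lm}

\begin{proof}
The integral $\int\Theta_\lambda f$ unfolds to the integral of $W_\lambda$ against the $\psi^{-1}$-Whittaker function of $f$, which is a product of local integrals. Suppose that it is non-zero. The assertions at the places $v\neq\fq$ follow from the choice of the local data. The component $\sigma_\fq$ has a $K_1$-fixed vector and an odd central character, so its conductor exponent is $1$.

For $v\notin S$, only the new vector of $\sigma_v$ contributes. Its normalized Whittaker function takes the value $\delta^{1/2}(\varpi_v^{\lambda_v})s_{\lambda_v}(\alpha_v(\sigma))$ at $\varpi_v^{\lambda_v}$, by \cite{Shi} and \cite[Theorem 4.1]{Mi}. This gives the identity.
\end{proof}

Let $\omega_\sigma$ be the spherical function of $\tilde\sigma_\infty$. For $x\in G(F_\infty)$ acting by right translation, the lemma gives
\begin{equation}\label{E:planch}
\mathsf V^{-1}\langle x\cdot\Theta_c,\Theta_{c'}\rangle=\int T_c(\sigma)\ol{T_{c'}(\sigma)}\,\omega_\sigma(x)\,d\mu^0(\sigma).
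\end{equation}

\subsection{Archimedean parameters}
Let $\mathfrak S$ be the spherical unitary dual of $G(F_\infty)$. Write $\nu=(\nu_{v,j})_{v\mid\infty,\,j\le N}$ for the Langlands parameter of a point of $\mathfrak S$. By the Bochner--Godement theorem, the function
\[
\omega_\infty(x)=\langle x\cdot\phi_\infty,\phi_\infty\rangle/\|\phi_\infty\|^2
\]
equals $\int\omega_\sigma(x)\,d\mu_\infty$ for a probability measure $\mu_\infty$ on $\mathfrak S$. Since $U(F_\infty)$ is amenable, $\mu_\infty$ is supported on the tempered part, where $\Re\nu=0$.

Choose $\eta>0$ such that all $L(s,\pi_{a,v})$ and $L(s,\tilde\pi_{a,v})$ with $v\mid\infty$ are holomorphic for $\Re s>\frac12-4\eta$. Fix a non-negative $u\in C_c(\mathfrak S)$, supported where all $|\Re\nu_{v,j}|\le\eta$, with $\int u\,d\mu_\infty=1$. Our family is given by the measure
\[
d\mu(\sigma)=u(\sigma_\infty)\,d\mu^0(\sigma).
\]

Let $\pi\in\cA_n$ be one of the $\pi_a$. For $\sigma$ in the family, put $\ell_\pi(s)=L(\frac12+s,\pi\times\sigma)$. The local factors at finite $v\in S$ equal $1$, because $\sigma_v$ is supercuspidal and $n<N$. The conductor of $\pi\times\sigma$ is $C_\pi q^n$, with $C_\pi$ independent of $\sigma$ and $\fq$. Hence the functional equation takes the form
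\begin{equation}\label{E:FE}
\ol{\ell_\pi(-\bar s)}=\epsilon_{\pi,\sigma}\,q^{ns}\,\gamma_{\pi,\nu}(s)\,\ell_\pi(s),\qquad|\epsilon_{\pi,\sigma}|=1,
\end{equation}
where $\nu$ is the parameter of $\sigma_\infty$ and
\[
\gamma_{\pi,\nu}(s)=C_\pi^s\prod_{v\mid\infty}\prod_{j=1}^N\frac{L(\frac12+s+\nu_{v,j},\pi_v)}{L(\frac12-s-\nu_{v,j},\tilde\pi_v)}.
\]
This function is holomorphic in $(s,\nu)$ for $\Re s>-\eta$ and $|\Re\nu_{v,j}|<3\eta$. It is non-zero when in addition $\Re s<\eta$. It grows polynomially in $s$ on vertical strips, locally uniformly in $\nu$.

\subsection{An orthogonality criterion}
Let $\|\cdot\|$ be the adelic height of a row vector, that is, the product of the standard $K_v$-invariant local norms. Put
\[
\fm(g)=\min_{0\ne y\in F^N}\|yg\|\qquad(g\in G(\bA)).
\]
We use two facts from the geometry of numbers. First, $\fm(g)^N\ll|\det g|$. Second, a fixed compact subset of $\bA^N$ contains $O(1+\fm(g)^{-N})$ points of $F^Ng$.

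We call a rapidly decreasing sequence $c$, depending on $\fq$, \emph{tight} if there are fixed $b>0$ and $B$ such that, for every $A$,
\begin{equation}\label{E:tight}
\Xi_c(g)\ll q^{B+(1-b)A}\,\fm(g)^{A-B}.
\end{equation}
Write $\langle c,c'\rangle=\sum c_\lambda\ol{c'_\lambda}$ and $\|c\|^2=\langle c,c\rangle$.

\begin{prop}\label{P:orth}
If $c$ and $c'$ are tight, then
\[
\int T_c\ol{T_{c'}}\,d\mu=\langle c,c'\rangle+o\big((1+\|c\|)(1+\|c'\|)\big).
\]
The error term depends on $c,c'$ only through their norms and the constants in \eqref{E:tight}.
\end{prop}

\begin{proof}
Let $x$ lie in a fixed compact subset of $G(F_\infty)$. We have
\[
\langle x\cdot\Theta_c,\Theta_{c'}\rangle=\int_{G(F)\bs G(\bA)}\ \sum_{\gamma,\gamma'\in P(F)\bs G(F)}\Xi_c(\gamma gx)\,\ol{\Xi_{c'}(\gamma'g)}\,dg.
\]
The $\psi$-Whittaker coefficient of $\Xi_{c'}$ is $W_{c'}$. The terms with $e\gamma'=\pm e\gamma$ therefore unfold to $2\langle x\cdot W_c,W_{c'}\rangle=\mathsf V\omega_\infty(x)\langle c,c'\rangle$.

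Consider any other non-zero term. Then $|\det g|\ll1$, and the vectors $e\gamma g$ and $e\gamma'g$ lie in a fixed compact set. In particular, there are $O(\fm(g)^{-2N})$ such terms. Both vectors are congruent to $\pm e$ modulo $\fq$. For a suitable sign, the non-zero vector $y=e\gamma\pm e\gamma'$ thus satisfies $\|yg\|\ll q^{-1}$. So these terms occur only where $\fm(g)\ll q^{-1}$, and by \eqref{E:tight} they contribute
\[
\ll q^{2B+2(1-b)A}\,q^{-(2A-2B-3N)}\int_{|\det g|\ll1}|\det g|\,dg.
\]
Taking $A$ large and using \eqref{E:planch}, we get
\[
\int T_c\ol{T_{c'}}\,\omega_\sigma(x)\,d\mu^0=\omega_\infty(x)\langle c,c'\rangle+O(q^{-1}).
\]
In particular, $\int|T_c|^2d\mu^0\ll1+\|c\|^2$. Now integrate the identity against $f(x)$, where $f$ is continuous, compactly supported and bi-$K_\infty$-invariant. The transforms $\sigma\mapsto\int f\omega_\sigma$ are dense in $C_0(\mathfrak S)$, by the Stone--Weierstrass theorem. Approximating $u$ uniformly by such transforms, and bounding the error by the Cauchy--Schwarz inequality, proves the proposition.
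\end{proof}

\section{Dirichlet polynomials}\label{S:dir}

In this section and the next, $\tau_1,\ldots,\tau_m$ is a list drawn from $\{\pi_1,\ldots,\pi_r\}$, with repetitions allowed. We write $n_i$ for the degree of $\tau_i$, put $\ell_i=\ell_{\tau_i}$, and assume that
\[
n_1+\cdots+n_m<N.
\]
Write $i\sim j$ if $\tau_i\simeq\tau_j$. Let $\kappa$ be the number of ordered pairs $(i,j)$ with $i\sim j$. Let $\mathfrak W$ be the group of permutations $p$ with $p(i)\sim i$ for all $i$.

\subsection{Admissible weights}
For $s\in\bC^m$, let $\alpha_v(s)\in\bC^N$ be the union of the Satake parameters of the $\tau_i|\det|^{s_i}$, completed by zeros. Put $c_\lambda(s)=\|\lambda\|^{-1/2}\prod_vs_{\lambda_v}(\alpha_v(s))$. Cauchy's identity gives
\begin{align}
\sum_\lambda c_\lambda(s)s_\lambda(\sigma)&=\prod_i\ell_i(s_i),\label{E:C1}\\
\sum_\lambda c_\lambda(s)\ol{c_\lambda(s')}&=\prod_{i,j}L^S(1+s_i+\ol{s_j'},\tau_i\times\tilde\tau_j).\label{E:C2}
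\end{align}
The first series converges absolutely when all $\Re s_i$ are large. The second does so when all $\Re s_i,\Re s_j'>0$.

For $i<j$, define
\[
d_{ij}(w)=\begin{cases}w&\text{if $i\sim j$},\\ 1-w/(\ii t\cL)&\text{if $\tau_j\simeq\tau_i|\det|^{\ii t}$ with $t\neq0$},\\ 1&\text{otherwise}.\end{cases}
\]
Then $d_{ij}(\cL s)L^S(1+s,\tau_i\times\tilde\tau_j)$ is entire. For $I\subset\{1,\ldots,m\}$, put
\[
D_I(w)=\prod_{i<j\text{ in }I}d_{ij}(w_i-w_j),\qquad\Delta_I(w)=\prod_{i<j\text{ in }I,\ i\sim j}(w_i-w_j).
\]
We omit $I$ when it is the full set. Note that $D_I/\Delta_I$ is a polynomial which tends to $1$.

We call a function $h$, which may depend on $q$, \emph{admissible} if the following holds for some fixed partition $\{1,\ldots,m\}=I\sqcup J$ and some fixed $0<b<1/(4N^2)$. We have $h=D_Ih_0$, where $h_0$ is holomorphic on a neighbourhood of $\{\Re w_i\ge0\}$ and, for every $A$,
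\begin{equation}\label{E:adm}
h_0(w)\ll e^{\sum_i\beta_i\Re w_i}(1+|w|)^{-A}\qquad(0\le\Re w_i\le A\cL).
\end{equation}
Here $\beta_i=n_i-4N^2b$ for $i\in I$, and $\beta_i=b$ for $i\in J$.

For such $h$, put $c(h)_\lambda=\int h(w)c_\lambda(w/\cL)\,dw$. By \eqref{E:C1},
\[
T_h(\sigma):=T_{c(h)}(\sigma)=\int h(w)\prod_i\ell_i(w_i/\cL)\,dw,
\]
on any vertical contour with $\Re w_i\ge0$. Informally, $T_h$ is a multiple Dirichlet polynomial of length $q^{\beta_i}$ in the $i$-th variable.

\begin{prop}\label{P:tight}
Let $h$ be admissible. There is a tight sequence $c^\sharp$ such that $c(h)_\lambda-c^\sharp_\lambda\ll(q\|\lambda\|)^{-A}$ for every $A$. All constants depend on $h$ only through $b$ and the constants in \eqref{E:adm}.
\end{prop}

\begin{proof}
The proof has three steps.

\subsection*{Step 1}
We first define $c^\sharp$. Add copies of the trivial character of $\GL_1$ to the list until the degrees add up to $N$. Put the new indices in $J$, with $\beta_i=0$. Let $\tilde V$ be the Mellin transform of a function $V\in C_c^\infty((\frac12,2))$ with $V(1)=1$, and set
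\[
H(s)=\cL^mh(\cL s_1,\ldots,\cL s_m)\prod_{i\text{ new}}\tilde V(s_i).
\]
Integration against $\tilde V$ extracts the constant term of a Dirichlet series. Hence $c(h)_\lambda=\int H(s)c_\lambda(s)\,ds$, where $c_\lambda(s)$ now refers to the enlarged list. Renumber this list so that the indices in $J$ come first. Fix a real vector $s^0$ whose entries $s_i^0$ and differences $s^0_i-s^0_{i+1}$ are all large.

Let
\[
Z(s)=\prod_{i<j}L^S(1+s_i-s_j,\tau_i\times\tilde\tau_j).
\]
Let $Z^\sharp$ be the same product, except that each factor with $i\in J$ is replaced by the part of its Dirichlet series over ideals of norm at most $q^{Nb}$. Put $H^\sharp=HZ^\sharp$ and
\[
c^\sharp_\lambda=\int_{\Re s=s^0}H^\sharp(s)Z(s)^{-1}c_\lambda(s)\,ds.
\]

The difference $Z-Z^\sharp$ is a sum of boundedly many products, each containing the tail of a factor $(i,j)$ with $i\in J$. In such a term, move $s_1,\ldots,s_i$ to the right by $t$. The function $Z^{-1}$ and the other factors remain bounded. The tail gains $q^{-Nbt}$, while $H$ loses at most $q^{(N-1)bt}$. Moving all the variables to the right by a further $A$ gains $\|\lambda\|^{-A}$, at the cost of $q^{O(A)}$. With $t$ large in terms of $A$, we obtain $c(h)_\lambda-c_\lambda^\sharp\ll(q\|\lambda\|)^{-A}$.

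The factor $D_I$ cancels the poles of $Z^\sharp$, so $H^\sharp$ is holomorphic for $\Re s_i\ge0$. Suppose that the single variable $s_i$ is moved from $s^0$ to the right by $t$. Then at most $N-1$ truncated factors grow, each by at most $q^{Nbt}$. For every $i$, we have $\beta_i+(N-1)Nb\le(1-b)n_i$. Writing $\mathbf e_i$ for the $i$-th basis vector, we conclude that for every $A'$,
\begin{equation}\label{E:Hsharp}
H^\sharp(s)\ll q^{B+(1-b)A}(1+|s|)^{-A'}\quad\text{on }\Re s=s^0+(A/n_i)\mathbf e_i.
\end{equation}

\subsection*{Step 2}
Next we express $\Xi_{c^\sharp}$ through Eisenstein series. Suppose that $\Xi_{c^\sharp}(g)\ne0$. Then $|\det g|\ll1$, and $g_S=p_Sk_S$ with $p_S\in P(F_S)$ and $k_S$ in a fixed compact set. Put $g'=p_Sg^S$, so that $\fm(g')\asymp\fm(g)$.

For $v\in S$, apply Lemma \ref{L:kir} to the function $p\mapsto|\det p|^{-1/2}\phi_v(pk_v)$. As $k_S$ varies, these functions form a bounded set, which is finite when $v$ is finite. For $v\notin S$, take the spherical section. This gives a global section $f_s$, induced from the standard parabolic subgroup $Q$ of type $(n_i)$. Its Eisenstein series $E(\cdot,f_s)$ converges absolutely on $\Re s=s^0$.

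With a suitable constant normalization of $f_s$, the Whittaker coefficient of this series is
\[
Z(s)^{-1}\prod_{v\in S}W(\cdot,f_{s,v})\prod_{v\notin S}W^\circ_{s,v},
\]
where $W^\circ_{s,v}$ is the normalized spherical Whittaker function with parameter $\alpha_v(s)$ (\cite{CS}, \cite[Chapter 7]{Sh}). Since $S$ contains a finite place, Lemma \ref{L:kir}(1) shows that the constant terms of $E(\cdot,f_s)$ along all $V_j$ vanish on $P(\bA)g'$. This is the only property used in the Fourier expansion of Piatetski-Shapiro and Shalika. Thus $E(g',f_s)$ is the sum of its Whittaker coefficient at the points $\gamma g'$, for $\gamma\in U(F)\bs P(F)$.

Let $\Phi=\bigotimes_{v\notin S}\Phi_v$. Here $\Phi_v$ is the characteristic function of $\fo_v^N$ for $v\ne\fq$, and $\Phi_\fq$ equals $\pm1$ on $\pm e+\fq\fo_\fq^N$ and $0$ elsewhere. By Shintani's formula,
\[
\Phi(eg^S)|\det g^S|^{1/2}\prod_{v\notin S}W^\circ_{s,v}(g_v)=\sum_\lambda c_\lambda(s)\prod_{v\notin S}W_{\lambda_v}(g_v).
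\]
Combining these facts, we obtain
\begin{equation}\label{E:Xi}
\Xi_{c^\sharp}(g)=\Phi(eg^S)|\det g'|^{1/2}\sum_{\gamma\in Q(F)\bs G(F)}\int_{\Re s=s^0}H^\sharp(s)f_s(\gamma g')\,ds.
\end{equation}

\subsection*{Step 3}
Finally, we bound \eqref{E:Xi} term by term. Write $\gamma g'=u\diag(y_1,y_2,\ldots)k$ according to the Iwasawa decomposition for $Q$. Looking at the first non-zero block of a vector in $F^N$, we find an index $i$ with
\[
\fm(y_i)\le\fm(\gamma g')=\fm(g').
\]
Put $f^0(\gamma g')=\delta_Q^{1/2}(y)\prod_j|\det y_j|^{s_j^0}$. Cusp forms decrease rapidly, with bounds controlled by Sobolev norms (\cite[I.2]{MW}). In the $i$-th block this gives a factor $(\fm(y_i)|\det y_i|^{-1/n_i})^A$. Since the sections are moderate, on $\Re s=s^0+(A/n_i)\mathbf e_i$ we have
\[
f_s(\gamma g')\ll(1+|s|)^{O_A(1)}f^0(\gamma g')\,\fm(y_i)^A.
\]
Move the contour to this position and apply \eqref{E:Hsharp}. The integral in \eqref{E:Xi} is then
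\[
\ll q^{B+(1-b)A}\,\fm(g)^Af^0(\gamma g').
\]
The sum of $f^0(\gamma g')$ over $\gamma$ is a fixed convergent Eisenstein series, so it has moderate growth. As $|\det g'|\ll1$, reduction theory bounds it by $O(\fm(g)^{-B})$. This proves \eqref{E:tight}.
\end{proof}

\subsection{The diagonal term}
Let $\mathfrak a$ be the leading Laurent coefficient of $\prod_{i,j}L^S(s,\tau_i\times\tilde\tau_j)$ at $s=1$, for the original list. The pole has order $\kappa$, and $\mathfrak a>0$. For functions $X,X'$ on the family, put
\[
\langle X,X'\rangle_q=\frac1{\mathfrak a\cL^\kappa}\int X\ol{X'}\,d\mu,\qquad\|X\|_q^2=\langle X,X\rangle_q.
\]

\begin{cor}\label{C:diag}
Let $h,h'$ be admissible. Then $\|T_h\|_q\ll1$, with the same uniformity as in Proposition \ref{P:tight}. Fix $x\in\bR_{>0}^m$, and suppose that $h\to\Delta\wh\Gamma$ and $h'\to\Delta\wh{\Gamma'}$ pointwise on $\Re w=x$, where $e^{x\cdot\xi}\Gamma(\xi)$ and $e^{x\cdot\xi}\Gamma'(\xi)$ are Schwartz functions. Then
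\[
\langle T_h,T_{h'}\rangle_q\longrightarrow\sum_{p\in\mathfrak W}\operatorname{sgn}(p)\int_{\bR_{>0}^m}\Gamma(\xi)\ol{\Gamma'(p\xi)}\,d\xi.
\]
\end{cor}

\begin{proof}
By Propositions \ref{P:orth} and \ref{P:tight}, it suffices to treat $\langle c(h),c(h')\rangle$. By \eqref{E:C2}, this equals
\[
\iint h(w)\ol{h'(w')}\prod_{i,j}L^S\Big(1+\frac{w_i+\ol{w_j'}}{\cL},\tau_i\times\tilde\tau_j\Big)\,dw\,dw',
\]
taken over $\Re w=\Re w'=x$. The product is $O(\cL^\kappa(1+|w|+|w'|)^B)$. Indeed, a factor with $i\not\sim j$ can be near a pole only if $|w|+|w'|\gg\cL$. This gives the first assertion.

After division by $\mathfrak a\cL^\kappa$, the product tends to $\prod_{i\sim j}(w_i+\ol{w'_j})^{-1}$, and dominated convergence applies. By Cauchy's determinant formula,
\[
\frac{\Delta(w)\ol{\Delta(w')}}{\prod_{i\sim j}(w_i+\ol{w_j'})}=\sum_{p\in\mathfrak W}\operatorname{sgn}(p)\int_{\bR_{>0}^m}e^{-w\cdot\xi-\ol{w'}\cdot p\xi}\,d\xi.
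\]
Laplace inversion in $w$ and $w'$ finishes the proof.
\end{proof}

\section{Mean values}\label{S:mean}

For $z\in\bC^m$, define a function $X(z)$ on the family, and a vector $Y(z)$ in $L^2(\prod_i(0,n_i))$, by
\[
X(z)=\prod_{i=1}^m\ell_i(z_i/\cL),\qquad
Y(z)(\xi)=\frac1{|\mathfrak W|^{1/2}\Delta(z)}\sum_{p\in\mathfrak W}\operatorname{sgn}(p)\,e^{-z\cdot p\xi}.
\]
Both are entire in $z$.

\begin{prop}\label{P:mean}
We have $\langle X(z),X(z')\rangle_q\to\langle Y(z),Y(z')\rangle$, locally uniformly in $z,z'\in\bC^m$.
\end{prop}

\begin{proof}
Let $z,z'$ lie in a fixed compact set. For $\Psi\in C_c^\infty(\bR^m)$, put
\[
T[\Psi]=\int D(w)\wh\Psi(w)\prod_i\ell_i(w_i/\cL)\,dw.
\]

\subsection*{Step 1}
Choose smooth functions $\theta_i$, supported in $[-2,n_i+2]$ and equal to $1$ on $[-1,n_i+1]$. Put $\Psi_z(\xi)=\prod_ie^{-z_i\xi_i}\theta_i(\xi_i)$. We claim that, uniformly on the family,
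\begin{equation}\label{E:afe}
T[\Psi_z]=D(z)X(z)+O(q^{-A}).
\end{equation}
It suffices to show in one variable that, for each integer $k\ge0$,
\[
\int w^k\ell(w/\cL)\,\wh\theta(w-z)\,dw=z^k\ell(z/\cL)+O(q^{-A}).
\]
Indeed, the left-hand side is trivially $O(q^B)$, so such identities may be multiplied.

Write $\theta'=\theta_-+\theta_+$, with supports in $[-2,-1]$ and $[n+1,n+2]$. Then $\wh\theta(w)=-(\wh\theta_-(w)+\wh\theta_+(w))/w$ and $\wh\theta_+(0)=-1$. Start with a contour to the right of $z$. Moving the part with $\theta_-$ to $\Re w=A\cL$ shows that it is $O(q^{-A})$. Move the part with $\theta_+$ to $\Re w=-A\cL$. The residue at $z$ is $z^k\ell(z/\cL)$. By \eqref{E:FE}, the remaining integral is $O(q^{nA}q^{-(n+1)A})$. This proves \eqref{E:afe}.

\subsection*{Step 2}
We now cut $\Psi_z$ into pieces. Let $\e>0$ be small, and put $\e_l=(8N^2)^l\e$. Choose a smooth partition of unity $1=\sum_{l=0}^{m+2}\chi_l$ on $\bR$, with $\chi_l^{(k)}\ll\e^{-k}$, such that
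\begin{itemize}
\item $\chi_0$ is supported in $(-\infty,2\e_0]$;
\item $\chi_l$ is supported in $[\e_{l-1},2\e_l]$ for $1\le l\le m+1$;
\item $\chi_{m+2}$ is supported in $[\e_{m+1},\infty)$.
\end{itemize}
Then $\Psi_z$ is the sum of the $(m+3)^m$ pieces
\[
\Psi(\xi)=\Psi_z(\xi)\prod_i\chi_{l_i}(n_i-\xi_i).
\]
For each piece, some $l\in\{1,\ldots,m+1\}$ differs from all the $l_i$. Put $I=\{i:l_i>l\}$, $J=\{i:l_i<l\}$ and $b=2\e_{l-1}$. On the support of $\Psi$, we have
\begin{equation}\label{E:supp}
\xi_i\le n_i-4N^2b\quad(i\in I),\qquad n_j-\xi_j\le b\quad(j\in J).
\end{equation}

Let $\Psi_z^0$ be the piece with all $l_i=m+2$. For this piece $J$ is empty, so $D\wh{\Psi^0_z}$ is admissible. Corollary \ref{C:diag} gives
\begin{equation}\label{E:mainpiece}
\lim_{q\to\infty}\langle T[\Psi^0_z],T[\Psi^0_{z'}]\rangle_q=\Delta(z)\ol{\Delta(z')}\langle Y(z),Y(z')\rangle+O(\e).
\end{equation}

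\subsection*{Step 3}
We show that every other piece satisfies
\begin{equation}\label{E:bdry}
\limsup_{q\to\infty}\|T[\Psi]\|_q^2\ll\e.
\end{equation}
Let $\mathcal E$ be the set of pairs $(j,i)\in J\times I$ with $j\sim i$. Expand
\[
D=D_I\Delta_J\sum_\alpha a_\alpha w^\alpha.
\]
The coefficients $a_\alpha$ are bounded, and they tend to $0$ unless $|\alpha|=|\mathcal E|$.

The contribution of $w^\alpha$ to $T[\Psi]$ is the product of an integral over $(w_i)_{i\in I}$ and an integral over $(w_j)_{j\in J}$. We may replace the second integral by its complex conjugate without changing absolute values. Put its contour on $\Re w_j=0$ and apply \eqref{E:FE}. We find that the contribution has the same absolute value as $T_{h_{\alpha,\nu}}(\sigma)$, where $\nu$ is the parameter of $\sigma_\infty$ and
\[
h_{\alpha,\nu}(w)=D_I(w)\Delta_J(w)\,w^\alpha\,\wh{\Psi^\flat}(w)\prod_{j\in J}\gamma_{\tau_j,\nu}(w_j/\cL).
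\]
Here $\Psi^\flat$ is obtained from the product $\Psi$ by conjugating its factors with $j\in J$ and substituting $n_j-\xi_j$ for $\xi_j$ in them.

Fix a compact set $\mathcal N$ of parameters, with all $|\Re\nu_{v,j}|\le2\eta$, which contains the polydisc of radius $\eta$ about the parameter of each point in the support of $u$. By \eqref{E:supp}, the weights $h_{\alpha,\nu}$ are admissible, uniformly for $\nu\in\mathcal N$. The function $T_{h_{\alpha,\nu}}(\sigma)$ is holomorphic in $\nu$. Hence the mean value inequality gives
\[
\|T[\Psi]\|_q^2\ll\sum_\alpha|a_\alpha|^2\int_{\mathcal N}\|T_{h_{\alpha,\nu}}\|_q^2\,d\nu,
\]
where $\nu$ is now independent of $\sigma$. By Corollary \ref{C:diag}, the integrands are bounded for fixed $\e$. So only the terms with $|\alpha|=|\mathcal E|$ survive in the limit.

Take such an $\alpha$, and use the contour $\Re w_i=1$ for $i\in I$ and $\Re w_j=2$ for $j\in J$. On it, $h_{\alpha,\nu}$ tends to $\pm\prod_{j\in J}\gamma_{\tau_j,\nu}(0)\cdot\Delta\wh\Gamma$, where
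\[
\wh\Gamma(w)=\frac{w^\alpha\,\wh{\Psi^\flat}(w)}{\prod_{(j,i)\in\mathcal E}(w_j-w_i)}.
\]
Since $(w_j-w_i)^{-1}=\int_0^\infty e^{-t(w_j-w_i)}dt$, we have
\[
\Gamma(\xi)=\pm\int_{\bR_{>0}^{\mathcal E}}(\partial^\alpha\Psi^\flat)\Big(\xi+\sum_{(j,i)\in\mathcal E}t_{ji}(\mathbf e_j-\mathbf e_i)\Big)\,dt.
\]
Let $\xi\in\bR^m_{>0}$. By \eqref{E:supp}, the integrand vanishes unless all $t_{ji}\le b$ and $\xi_j\le b$ for all $j\in J$. As $b\asymp\e$, it follows that $\Gamma(\xi)\ll\e^{-|\alpha|}\e^{|\mathcal E|}=1$.

Moreover, the support of $\Gamma$ in $\bR_{>0}^m$ has volume $O(\e)$. If $J\neq\emptyset$, this is because it is bounded and $\xi_j\le b$ on it. If $J=\emptyset$, it is because $\Gamma=\Psi$ and some $l_i\le m+1$. Corollary \ref{C:diag} now yields \eqref{E:bdry}.

Combine \eqref{E:afe}, \eqref{E:mainpiece} and \eqref{E:bdry}, and let $\e\to0$. We obtain the asserted limit with both sides multiplied by $\Delta(z)\ol{\Delta(z')}$. All the bounds are locally uniform in $z,z'$, so the convergence is locally uniform by Vitali's theorem. Finally, Cauchy's formula on a torus with distinct radii, on which $\Delta$ does not vanish, removes the factors $\Delta$.
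\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

\subsection{Construction of the weight}
Fix $n\ge1$, and put $e_z(\xi)=e^{-z\xi}\in L^2(0,n)$. Equip the exterior powers of $L^2(0,n)$ with the inner product given by Gram determinants. Define the symmetric entire function
\[
Y_{n,k}(z_0,\ldots,z_k)=\frac{e_{z_0}\wedge\cdots\wedge e_{z_k}}{\prod_{i<j}(z_i-z_j)}.
\]
If the list $(\tau_i)$ consists of $k+1$ copies of each $\pi_a$, then the vector $Y$ of \S\ref{S:mean} is isometrically identified with $\bigotimes_aY_{n_a,k}$. By a \emph{jet functional}, we mean a finite linear combination of partial derivatives at the origin of $\bC^k$.

\begin{lm}\label{L:weight}
Let $d\ge0$ and $\e>0$. For every sufficiently large $\rho$, the following holds. Let $\zeta_1,\ldots,\zeta_d\in\ii\bR$ and $R>0$, and put $p(z)=\prod_j(z-\zeta_j)$. Then for all large $k$, there are a jet functional $\cD$ and a unit vector $y$ such that
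\[
\big\|e^{nz/2}p(z)^{-1}\,\cD Y_{n,k}(z,\cdot)-y\big\|\le\e
\]
whenever $|z|\le R$ and $|z-\zeta_j|\ge\rho$ for all $j$.
\end{lm}

\begin{proof}
For a polynomial $u(\xi)$, let $[u]$ be the functional $g\mapsto u(-d/dw)g|_{w=0}$. Put $\partial_z=d/d\xi+z$. Then
\[
[u](w\mapsto e_w)=u,\qquad[u]\big((z-w)g\big)=[\partial_zu](g).
\]
For $\mathbf u=u_1\wedge\cdots\wedge u_k$, define a jet functional on symmetric functions $g$ by
\[
\cD_{\mathbf u}\,g=\big([u_1]\otimes\cdots\otimes[u_k]\big)\Big(g(z_1,\ldots,z_k)\prod_{1\le i<j\le k}(z_i-z_j)\Big),
\]
and extend this definition linearly in $\mathbf u$. By continuity we may assume that $z\ne0$, so that $\partial_z$ is invertible on polynomials. Let it act on wedge products factor by factor. The two identities above give
\begin{equation}\label{E:wedge}
\cD_{\mathbf u}Y_{n,k}(z,\cdot)=e_z\wedge\partial_z^{-1}\mathbf u.
\end{equation}

Fix real functions $\vartheta_1,\ldots,\vartheta_d\in C_c^\infty(0,n)$ of norm $1$ with disjoint supports, and let $C$ bound the norms of their derivatives. The functions $\varphi_j=e^{\zeta_j\xi}\vartheta_j$ are orthonormal. Let $\iota(\varphi)$ denote contraction with the functional $u\mapsto\int u\varphi$; its operator norm is at most $\|\varphi\|$. Put $M=k+d$ and
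\[
\mathbf b=1\wedge\xi\wedge\cdots\wedge\xi^{M-1},\qquad\mathbf u=\iota(\varphi_1)\cdots\iota(\varphi_d)\mathbf b.
\]
Integration by parts gives $\int(\partial_zu)\varphi_j=\int u\,\varphi_{j,z}$, where
\[
\varphi_{j,z}=z\varphi_j-\varphi_j'=(z-\zeta_j)\varphi_j-e^{\zeta_j\xi}\vartheta_j'.
\]
Hence $\partial_z^{-1}\iota(\varphi_j)=\iota(\varphi_{j,z})\partial_z^{-1}$. Also $\int e_z\varphi_{j,z}=0$, because $\partial_ze_z=0$. Since $\partial_z\mathbf b=z^M\mathbf b$, the identity \eqref{E:wedge} becomes
\begin{equation}\label{E:contr}
\cD_{\mathbf u}Y_{n,k}(z,\cdot)=(-1)^d\,\iota(\varphi_{1,z})\cdots\iota(\varphi_{d,z})\big(z^{-M}e_z\wedge\mathbf b\big).
\end{equation}

We next let $M\to\infty$. Let $P_j$ be the orthonormal Legendre polynomials on $(0,n)$, and let $r_j$ be the norm of the monic multiple of $P_j$. The minimal property of monic orthogonal polynomials gives $r_{j+1}\le nr_j/2$. By Rodrigues' formula,
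\[
\langle e_z,P_j\rangle=e^{-nz/2}(-z)^j\,\frac{r_j}{j!}\,m_j(z),
\]
where $m_j(z)$ is the mean of $e^{-z(\xi-n/2)}$ for the probability density on $(0,n)$ proportional to $\xi^j(n-\xi)^j$. Thus $m_j(z)\to1$ uniformly for $|z|\le R$.

Only the terms with $j\ge M$ contribute to $e_z\wedge\mathbf b$. Those with $j>M$ have total norm $O(1/M)$ times that of the term $j=M$. Therefore
\[
z^{-M}e_z\wedge\mathbf b=c_M\,e^{-nz/2}\big(\mathbf p+o(1)\big),\qquad\mathbf p=P_0\wedge\cdots\wedge P_M,
\]
uniformly for $|z|\le R$, with a constant $c_M\ne0$.

Put $\cD=(-1)^dc_M^{-1}\cD_{\mathbf u}$ and $y_0=\iota(\varphi_1)\cdots\iota(\varphi_d)\mathbf p$. The number $\|y_0\|^2$ is the Gram determinant of the projections of the $\ol{\varphi_j}$ to the polynomials of degree at most $M$. So it tends to $1$. Expanding \eqref{E:contr} multilinearly, we find for $z$ as in the statement that
\[
\big\|e^{nz/2}p(z)^{-1}\cD Y_{n,k}(z,\cdot)-y_0\big\|\le(1+C/\rho)^d-1+o(1).
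\]
The lemma follows with $y=y_0/\|y_0\|$, as soon as $(1+C/\rho)^d-1<\e$.
\end{proof}

\subsection{Location of the zeros}
We prove assertion (2). Choose $0<\e<1$ so small that
\begin{equation}\label{E:eps}
32\,r(d+1)\,\e^2(1+\e)^{2r}<(1-\e)^{2r}.
\end{equation}
For each $a$, we apply Lemma \ref{L:weight} with $n=n_a$ and with as many points as there are indices $j$ with $a_j=a$. Take $\rho$ large enough for all these applications, and put
\[
\zeta_j=10\rho j\,\ii,\qquad R=10\rho(d+1),\qquad p_a(z)=\prod_{j:\,a_j=a}(z-\zeta_j).
\]
Let $\Omega$ be the set of $z$ with $|z|\le3R$ and $|z-\zeta_j|\ge\rho$ for all $j$. The lemma provides a common $k$ and jet functionals $\cD_a$ such that each function
\[
y_a(z)=e^{n_az/2}p_a(z)^{-1}\cD_aY_{n_a,k}(z,\cdot)
\]
stays within $\e$ of a fixed unit vector on $\Omega$. Set
\[
N_0=1+(k+1)(n_1+\cdots+n_r),\qquad R_0=2R,
\]
where $n_a$ is again the degree of $\pi_a$. Fix $N\ge N_0$.

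For $\sigma$ in the family, define
\[
g_a(z)=\frac{e^{n_az/2}\,\ell_{\pi_a}(z/\cL)}{p_a(z)},\qquad
\mathcal T=\prod_{a=1}^r\cD_a\Big(\prod_{i=1}^k\ell_{\pi_a}(z_i/\cL)\Big).
\]
With $z_*=2R$, put
\[
X_*=\mathcal T\prod_{a}g_a(z_*),\qquad X_a(z)=\mathcal T\,g_a(z)\prod_{a'\ne a}g_{a'}(z_*).
\]
Apply Proposition \ref{P:mean} to the list consisting of $k+1$ copies of each $\pi_a$. Its convergence is locally uniform, so it is preserved by jet functionals. Uniformly for $z\in\Omega$, we obtain
\begin{align*}
\|X_*\|_q&\longrightarrow\prod_a\|y_a(z_*)\|\ge(1-\e)^r,\\
\|X_a(z)-X_*\|_q&\longrightarrow\|y_a(z)-y_a(z_*)\|\prod_{a'\ne a}\|y_{a'}(z_*)\|\le2\e(1+\e)^r.
\end{align*}

Let $\mathcal C_0$ be the circle $|z|=2R$, and let $\mathcal C_j$ be the circle $|z-\zeta_j|=2\rho$ for $1\le j\le d$. The annuli $R\le|z|\le3R$ and $\rho\le|z-\zeta_j|\le3\rho$ lie in $\Omega$. For a holomorphic function $f$ on one of these annuli, the maximum of $|f|^2$ on the middle circle is at most $8$ times the average of $|f|^2$ over the annulus. By \eqref{E:eps}, it follows that for large $q$,
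\[
\int\sum_{a=1}^r\sum_{j=0}^d\max_{z\in\mathcal C_j}|X_a(z)-X_*|^2\,d\mu<\int|X_*|^2\,d\mu.
\]
Hence some $\sigma$ in the family satisfies $|X_a(z)-X_*|<|X_*|$ for every $a$ and on every circle. For this $\sigma$ we have $X_*\ne0$, and so
\[
|g_a(z)-g_a(z_*)|<|g_a(z_*)|\qquad(z\in\mathcal C_0\cup\cdots\cup\mathcal C_d).
\]
Thus $g_a$ has winding number zero along each $\mathcal C_j$. By the argument principle, $\ell_{\pi_a}(z/\cL)$ and $p_a(z)$ have the same number of zeros inside each $\mathcal C_j$.

Consequently, $\prod_a\ell_{\pi_a}(z/\cL)$ has exactly $d$ zeros inside $\mathcal C_0$. Exactly one of them lies inside $\mathcal C_j$ for each $j\ge1$, and it belongs to $\pi_{a_j}$. For large $q$, the functional equation \eqref{E:FE} shows that the zeros inside $\mathcal C_j$ are stable under $z\mapsto-\bar z$. The unique zero is therefore purely imaginary. The circles $\mathcal C_1,\ldots,\mathcal C_d$ bound disjoint discs, arranged in increasing order along the imaginary axis. Together with Lemma \ref{L:spec}, this proves (2).

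For assertion (1), apply (2) with $d=1$ and $a_1=1$, and replace $\sigma$ by $\sigma|\det|^{\ii t_1}$. This moves the zero to $s=\frac12$. Different primes $\fq$ give representations of different conductors, so there are infinitely many such $\sigma$. The proof of Theorem \ref{T:main} is complete.\qed

\begin{thebibliography}{CFKRS}

\bibitem[AF]{AF} L. Alp\"oge and R. Furman, \emph{More than two thirds of the zeta zeros are simple and on the critical line}, arXiv:2608.13637.

\bibitem[BZ]{BZ} I. N. Bernstein and A. V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. \'Ecole Norm. Sup. \textbf{10} (1977).

\bibitem[Bl]{Bl} V. Blomer, \emph{Period integrals and Rankin--Selberg $L$-functions on $\GL(n)$}, Geom. Funct. Anal. \textbf{22} (2012).

\bibitem[BP]{BP} E. Bombieri and A. Perelli, \emph{Distinct zeros of $L$-functions}, Acta Arith. \textbf{83} (1998).

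\bibitem[Bo]{Bo} A. R. Booker, \emph{$L$-functions as distributions}, Math. Ann. \textbf{363} (2015).

\bibitem[BG]{BG} D. Bump and A. Gamburd, \emph{On the averages of characteristic polynomials from classical groups}, Comm. Math. Phys. \textbf{265} (2006).

\bibitem[CS]{CS} W. Casselman and J. Shalika, \emph{The unramified principal series of $p$-adic groups II}, Compositio Math. \textbf{41} (1980).

\bibitem[Co]{Co} J. W. Cogdell, \emph{Lectures on $L$-functions, converse theorems, and functoriality for $\GL_n$}, Fields Inst. Monogr. \textbf{20}, 2004.

\bibitem[CPS]{CPS} J. W. Cogdell and I. I. Piatetski-Shapiro, \emph{Derivatives and $L$-functions for $\GL_n$}, Progr. Math. \textbf{323}, 2017.

\bibitem[CFKRS]{CFKRS} J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein and N. C. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. \textbf{91} (2005).

\bibitem[CKLT]{CKLT} B. Conrey, C.-H. Kwan, Y. Lin and C. L. Turnage-Butterbaugh, \emph{Critical zeros and unconditional mean value theorems for twisted $\mathrm{PGL}(2)$ and $\mathrm{PGL}(3)$ $L$-functions}, arXiv:2607.00282.

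\bibitem[DJN]{DJN} J. Dobrowolski, S. Jana and R. Nunes, \emph{Regularized spectral expansion of a Rankin--Selberg period and moments}, arXiv:2609.01358.

\bibitem[GS]{GS} S. Gelbart and F. Shahidi, \emph{Boundedness of automorphic $L$-functions in vertical strips}, J. Amer. Math. Soc. \textbf{14} (2001).

\bibitem[Ha]{Ha} R. R. Hall, \emph{A Wirtinger type inequality and the spacing of the zeros of the Riemann zeta-function}, J. Number Theory \textbf{93} (2002).

\bibitem[Jq1]{Jq1} H. Jacquet, \emph{Archimedean Rankin--Selberg integrals}, Contemp. Math. \textbf{489}, 2009.

\bibitem[Jq2]{Jq2} H. Jacquet, \emph{Distinction by the quasi-split unitary group}, Israel J. Math. \textbf{178} (2010).

\bibitem[JPSS]{JPSS} H. Jacquet, I. I. Piatetski-Shapiro and J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. \textbf{105} (1983).

\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. \textbf{103} (1981).

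\bibitem[Ja]{Ja} S. Jana, \emph{The second moment of $\GL(n)\times\GL(n)$ Rankin--Selberg $L$-functions}, arXiv:2012.07817.

\bibitem[KS]{KS} J. P. Keating and N. C. Snaith, \emph{Random matrix theory and $\zeta(1/2+it)$}, Comm. Math. Phys. \textbf{214} (2000).

\bibitem[LR]{LR} W. Luo and D. Ramakrishnan, \emph{Determination of modular forms by twists of critical $L$-values}, Invent. Math. \textbf{130} (1997).

\bibitem[MR]{MR} B. Mazur and K. Rubin, \emph{Selmer companion curves}, Trans. Amer. Math. Soc. \textbf{367} (2015).

\bibitem[Mi]{Mi} M. Miyauchi, \emph{Whittaker functions associated to newforms for $\GL(n)$ over $p$-adic fields}, J. Math. Soc. Japan \textbf{66} (2014).

\bibitem[MW]{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.

\bibitem[MM]{MM} M. R. Murty and V. K. Murty, \emph{Strong multiplicity one for Selberg's class}, C. R. Acad. Sci. Paris \textbf{319} (1994).

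\bibitem[PZ]{PZ} A. N. Parshin and Yu. G. Zarhin, \emph{Finiteness problems in Diophantine geometry}, Amer. Math. Soc. Transl. (2) \textbf{143} (1989).

\bibitem[Ra]{Ra} R. Raghunathan, \emph{Quotients of $L$-functions: degrees $n$ and $n-2$}, arXiv:2403.13895.

\bibitem[Sh]{Sh} F. Shahidi, \emph{Eisenstein series and automorphic $L$-functions}, Amer. Math. Soc. Colloq. Publ. \textbf{58}, 2010.

\bibitem[Shi]{Shi} T. Shintani, \emph{On an explicit formula for class-$1$ ``Whittaker functions'' on $\GL_n$ over $\mathfrak P$-adic fields}, Proc. Japan Acad. \textbf{52} (1976).

\bibitem[So]{So} K. Soundararajan, \emph{Extreme values of zeta and $L$-functions}, Math. Ann. \textbf{342} (2008).

\bibitem[Ve]{Ve} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. \textbf{172} (2010).

\bibitem[Wa]{Wa} N. R. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.

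\bibitem[Ya]{Ya} L. Yang, \emph{Relative trace formula and $L$-functions for $\GL(n+1)\times\GL(n)$}, arXiv:2303.02225.

\end{thebibliography}

\end{document}
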